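# The rank of a 3-manifold group bounds the Heegaard genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heegaard genus of a compact orientable 3-manifold with empty or toral boundary is bounded above by a function of the rank of its fundamental group. For closed hyperbolic manifolds, this also answers McMullen's question on embedded balls.

## 1. Introduction

All 3-manifolds are orientable. Write $g(M)$ for the Heegaard genus of $M$, and $\operatorname{rank}M$ for the least number of generators of $\pi_1M$.

A Heegaard splitting of high Hempel distance has minimal genus [STo]. Campisi and Rathbun [CR] used this to construct, in every closed 3-manifold, knots whose exteriors have any prescribed large genus. Such arguments leave open whether the fundamental group detects large genus.

For closed $M$ we have $\operatorname{rank}M\le g(M)$, and Waldhausen asked whether equality holds. It fails for Seifert manifolds [BZ], and the difference is unbounded for graph manifolds [SW] and for hyperbolic manifolds [Li]. It has remained open whether the genus is bounded by *any* function of the rank. The best previous results are the following.

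* Biringer and Souto [BS] bound the genus of a hyperbolic 3-manifold in terms of its rank and its injectivity radius.
* Zevenbergen [Ze] proves that genus equals rank for all but finitely many closed arithmetic hyperbolic 3-manifolds of each rank. That paper (October 2026) records the general question as open.

**Theorem 1.1.** There is a nondecreasing function $f$ such that every compact connected orientable 3-manifold $M$ with empty or toral boundary satisfies
$$g(M)\le f(\operatorname{rank}M).$$

**Corollary 1.2.**

1. The radius of an embedded ball in a closed hyperbolic 3-manifold is bounded in terms of the rank alone.
2. The tunnel number of a knot in a closed 3-manifold is bounded in terms of the rank of its group.
3. If $M\to M'$ is a $\pi_1$-surjective map of closed 3-manifolds, for instance a degree-one map, then $g(M')\le f(g(M))$.

Part 1 follows because the genus bounds this radius [BCW]. It answers the closed case of a 1989 question of McMullen, which [BS] answered under a lower bound on the injectivity radius. Parts 2 and 3 are immediate. The proof of Theorem 1.1 uses compactness and gives no explicit $f$.

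**Outline.** The main case is that of a closed hyperbolic $M$. We write $M$ as a long Dehn filling of a manifold $N$ without short geodesics (§3). If $N$ cannot be cut up in a tree-like way along surfaces of bounded size, it carries a *tangle* in the sense of Robertson and Seymour. This is a consistent choice of a small side for every bounded cut (§4).

We show that small sets lie in small immersed convex manifolds (§5). Consequently, subgroups with small convex cores and bounded Euler characteristic are closed under joins (§6). The constants do not deteriorate under iteration, so we can adjoin an unbounded number of cusp groups. This lets us pass to the filling and contradict the rank bound (§7). So $M$ has a tree-like decomposition, and an accessibility argument bounds the number of its pieces (§8).

The use of geometric limits and product regions follows [BS].

## 2. Conventions and quoted results

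Fix a small Margulis constant $\mu<1$. The *cusps* of $N=\mathbb H^3/\Gamma$ are the parabolic components of its $\mu$-thin part, and $N^0$ is the complement of their interiors.

The *depth* of a point is its distance from $N^0$. Its *shadow* is its image under the retraction $N\to N^0$ along the vertical rays of the cusps. For $X\subset N^0$, let $X^\uparrow$ be the set of points with shadow in $X$.

The cusps lift to disjoint horoballs, whose stabilizers are the *cusp groups*. For $Q\le\Gamma$, a *$Q$-horoball* is one of these with nontrivial stabilizer in $Q$. Write $\Lambda_Q$ for the limit set and $CC(Q)=\operatorname{hull}(\Lambda_Q)/Q$ for the convex core. The *systole* is the infimal length of a closed geodesic. For a surface of genus $g$ with $b$ boundary components put $\xi=3g-3+b$.

Let $Q\le\Gamma$ be finitely generated and nonelementary.

**(F1) Tameness** [Ag, CG, Bo, Ca1]. There are finitely many orbits of $Q$-horoballs. Their complement in $\mathbb H^3/Q$ has finitely many ends, each with a neighborhood $F\times[0,\infty)$ where $F$ is compact. Either the distance to $CC(Q)$ is proper on the end, or the end is *degenerate*. A degenerate end has $\xi(F)>0$ and a neighborhood inside $CC(Q)$. It is exited by simplicial hyperbolic surfaces homotopic to $F$ within the end.

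**(F2) Covering theorem** [Ca2]. If $N$ has infinite volume, each degenerate end of $Q$ has a neighborhood that finitely covers a product neighborhood of an end of $N^0$. We call the latter end degenerate too. Its level surfaces, and surfaces isotopic to them within the end, are called *fronts*. If $N$ has finite volume, then $Q$ is geometrically finite or a virtual fiber.

**(F3)** (Thurston.) If $Q$ is geometrically finite, $\partial CC(Q)$ is intrinsically a hyperbolic surface of area $4\pi|\chi(Q)|$. The boundary of a two-dimensional core means its double.

**(F4)** Let $W$ be a connected complete 3-manifold with locally convex boundary, locally isometrically immersed in a complete negatively curved 3-manifold $M$. Then $W$ is $\pi_1$-injective, and $\widetilde W$ embeds in $\widetilde M$ as a closed convex set.

**(F5) Amalgamation** (see [SSS]). Suppose $M$ has at most $n$ boundary tori and is cut by at most $n$ closed two-sided surfaces of genus $\le h$ into pieces of Heegaard genus $\le h$. Then $g(M)$ is bounded in terms of $n$ and $h$.

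## 3. Removing short geodesics

**Proposition 3.1.** For every $L$ there is $\varepsilon>0$ with the following property. Every closed hyperbolic $M$ is a Dehn filling of a finite-volume hyperbolic $N$ of systole $\ge\varepsilon$, along slopes of length $\ge L$ on $\partial N^0$. (We allow $N=M$.)

*Proof.* We may assume $L$ is large. Each torus of $\partial N^0$ has area $A\ge a$ for a universal $a>0$, and its cusp has volume $A/2$. Define $r_0$ by $2\pi\sinh r_0=L$, and put $\delta=\frac a4(1-\tanh r_0)$.

*Filling.* Suppose that filling one cusp of $N$ along a slope of length $\le L$ gives a hyperbolic $N'$. We claim that $\operatorname{vol}N'\le\operatorname{vol}N-2\delta$. The argument adapts a method of [AST].

Replace the cusp by a hyperbolic tube of radius $r\le r_0$ with isometric boundary and the given meridian. The tube has volume $\frac A2\tanh r$, so the volume drops by at least $2\delta$. Fill the other cusps in the same way along very long slopes.

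Near each junction the metric is $d\rho^2+e^{2(u+v)}dx^2+e^{2(u-v)}dy^2$, with scalar curvature $-4u''-6u'^2-2v'^2$. On leaving the tube, $u'$ jumps down from $(\coth r+\tanh r)/2$ to $1$. Hence $2u''+3u'^2+v'^2\le3$ distributionally. This convex inequality survives mollification, so there are approximating smooth metrics of scalar curvature $\ge-6-o(1)$.

By Perelman's theorem (see [AST]), the hyperbolic metric on a closed manifold minimizes volume among metrics of scalar curvature $\ge-6$. Letting the other slopes tend to infinity proves the claim.

*Drilling.* By the cone-deformation estimates of [HK, BB, FPS], there is $\varepsilon=\varepsilon(\delta)$ such that the following holds for any primitive geodesic $\gamma\subset N$ shorter than $\varepsilon$. The manifold $N-\gamma$ is hyperbolic, of volume less than $\operatorname{vol}N+\delta/2$, and it is nearly isometric to $N$ outside the tube of $\gamma$. In $N-\gamma$, the meridian of $\gamma$ and all slopes that had length $\ge L$ have length greater than $2\pi$.

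*Conclusion.* Consider the links $K\subset M$ all of whose sublinks have hyperbolic complement. The empty link is one. The quantity $\operatorname{vol}(M-K)-\delta|K|$ is nonnegative, so we may choose $K$ within $\delta/2$ of its infimum.

A meridian of length $\le L$ could be filled, lowering this quantity by at least $\delta$. So there is none. A geodesic shorter than $\varepsilon$ could then be drilled, lowering the quantity by more than $\delta/2$. The new link would be in our class by the $2\pi$-theorem and geometrization. So $N=M-K$ is as required. ∎

## 4. Tangles

Let $N$ have finite volume and systole $\ge\varepsilon$. Then $N^0$ has bounded geometry. So it has a triangulation whose simplices have diameter $\le1$, such that each unit ball meets at most $\Delta(\varepsilon)$ tetrahedra. Fix one, and let $\mathcal V$ be its set of tetrahedra. For $A\subset\mathcal V$, let $\lambda(A)$ be the number of faces between $A$ and $\mathcal V-A$.

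A *tangle of order $\theta$* is a family $\mathcal T$ of sets $A\subset\mathcal V$ with $\lambda(A)<\theta$ such that:

* if $\lambda(A)<\theta$, then $A$ or $\mathcal V-A$ belongs to $\mathcal T$;
* no three members of $\mathcal T$, not necessarily distinct, cover $\mathcal V$;
* no complement of a singleton belongs to $\mathcal T$.

By [RS, (3.5)], if $\theta>4$ and there is no tangle of order $\theta$, then there is a trivalent tree with leaf set $\mathcal V$ in which every edge cuts off a set $A$ with $\lambda(A)<\theta$.

Sections 5–7 prove the following.

**Theorem 4.1.** For every $k$ there is $L(k)$, and for every $k,\varepsilon$ there is $\theta(k,\varepsilon)$, with the following property. Let $N$ have finite volume and systole $\ge\varepsilon$. If filling all its cusps along slopes of length $\ge L(k)$ gives a manifold of rank $\le k$, then $N$ has no tangle of order $\theta(k,\varepsilon)$.

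## 5. Small sets lie in small convex manifolds

In this section $N_n=\mathbb H^3/\Gamma_n$ have finite volume and systole $\ge\varepsilon$, and carry tangles $\mathcal T_n$ of order tending to infinity. Fix a nonprincipal ultrafilter. Assertions are meant for almost all $n$, and "bounded" means bounded independently of $n$.

A sequence $K_n\subset N_n$ is *small* if $K_n\cap N_n^0$ is covered by some $A_n\in\mathcal T_n$ with $\lambda(A_n)$ bounded. The tangle axioms give the following.

* **(S1)** Sets of bounded diameter are small. So are finite unions of small sets, and bounded neighborhoods of small subsets of $N_n^0$.
* **(S2)** $N_n$ is not small.
* **(S3)** A small set of tetrahedra with bounded $\lambda$ belongs to $\mathcal T_n$.

Call a sequence of subgroups $H_n\le\Gamma_n$ *confined* if $H_n$ preserves a nonempty closed convex subset of $\mathbb H^3$ whose projection to $N_n$ is small and whose boundary has bounded depth.

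**Proposition 5.1.** If $K_n$ is small and path connected, then the image of $\pi_1K_n$ in $\Gamma_n$ is confined.

### Limits and their ends

Finitely many sequences of base points in $N_n^0$ determine a geometric limit $N_\infty$. It has one component for each class of base points at bounded distance from one another.

By the systole bound, $N_\infty$ has systole $\ge\varepsilon$, and $N_n^0$ converges to $N_\infty^0$. So there are compact sets $X_n$ exhausting $N_\infty^0$ and embeddings $\phi_n:X_n^\uparrow\to N_n$ that preserve depth and vertical rays and converge smoothly to isometries. By (S2), each component of $N_\infty$ has infinite volume. Its fundamental group need not be finitely generated.

Surfaces in $N^0$ are taken to be compact, two-sided and properly embedded. A connected $\pi_1$-injective surface with $\chi\ge0$ bounds a ball or is boundary parallel, so it cuts off a compact region. A *wall* is a connected co-oriented surface in $N_\infty^0$ with $\chi<0$ that is either $\pi_1$-injective or a front co-oriented towards its end.

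Call a finitely generated subgroup of $\pi_1N_\infty$ *good* if all the coverings of ends in (F2) have degree one.

**Lemma 5.2.** (a) Every finitely generated subgroup of $\pi_1N_\infty$ lies in a good one. (b) The group of a $\pi_1$-injective wall is good.

*Proof.* We use homology with coefficients in the adjoint representation on $\mathfrak{sl}_2\mathbb C$.

Suppose a degenerate end of $Q$ maps with degree $d>1$, inducing a covering $p:Y\to F'$ of level surfaces. Let $S$ be the image of $\pi_1F'$. The image of $\pi_1Y$ is $S_0=S\cap Q$, which is nonelementary and has index $d$ in $S$.

Since boundary curves are parabolic, the intersection forms on $H_1(F')$ and $H_1(Y)$ have ranks $2\xi(F')>0$ and $2\xi(Y)\ge2d\,\xi(F')$. The space $H_1(Y)$ is the orthogonal sum of $\ker p_*$ and the image of the transfer. Hence $\ker p_*$ is not isotropic.

On the other hand, suppose $Y$ lies in the boundary of an oriented 3-manifold $O$ over which the coefficients extend. Then the kernel of $H_1(Y)\to H_1(O)$ is isotropic. So $\ker p_*$ does not die in any such $O$.

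(a) Among finitely generated subgroups containing the given one, choose $Q$ with $\dim H_1(Q)$ least. Suppose $d>1$ for some end, and put $Q'=\langle Q,S\rangle$.

A cocycle on $S$ that vanishes on $S_0$ is the coboundary of an $S_0$-fixed vector, so it is zero. Thus $H^1(Q')\to H^1(Q)$ is injective, and $H_1(Q)\to H_1(Q')$ is onto. The image of $\ker p_*$ in $H_1(Q)$ is nonzero by the above, and it dies in $H_1(Q')$. This contradicts minimality.

(b) Let $Q=\pi_1F$, and suppose $d>1$ for some end. The lift of $F^\uparrow$ stabilized by $Q$ projects to a properly embedded two-sided $\pi_1$-injective surface in $\mathbb H^3/S$, with group $S_0$ and compact core $Y$. This splits $S$ over a subgroup of finite index, so $S$ fixes a vertex of the dual tree. The surface therefore bounds a region $O$ with $\pi_1O=S$. But $\ker p_*$ dies in $H_1(S)=H_1(O)$, a contradiction. ∎

Call a connected surface $F\subset N^0$ *$w$-regular* if it has area $\le w$ and $F^\uparrow$ is smooth, with normal injectivity radius $\ge1/w$ at all points of depth $\le1$. Such surfaces subconverge in the $C^1$ topology in geometric limits.

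**Lemma 5.3.** Given $\varepsilon$ and a surface type $F$, there is $w$ such that every degenerate end of type $F$, in a manifold of systole $\ge\varepsilon$, has $w$-regular fronts arbitrarily far out.

*Proof.* Far out in the end, the surfaces of (F1) have no short essential nonperipheral loops. So their parts outside the cusps have uniformly bounded diameter. By [FHS] there are embedded fronts in their 1-neighborhoods.

Suppose the lemma fails. Then there are ends $E_i$ and fronts $F_i$ of uniformly bounded diameter, such that the $i$-neighborhood of $F_i$ outside the cusps lies in $E_i$ and contains no $i$-regular front.

Take a geometric limit, and a compact connected submanifold $X$ of it whose images $\phi_i(X)$ contain neighborhoods of the $F_i$. Along a subsequence, the surfaces $\phi_i^{-1}(F_i)$ induce the same partition of the frontier components of $X$, so they are homologous. Fix one of them, and smooth it to a surface $F'$.

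The surfaces $\phi_i(F')$ are uniformly regular. Each is homeomorphic to $F$ and projects to $F$ with degree one. So it is $\pi_1$-injective in $E_i$, and is a front by [Wa]. This is a contradiction. ∎

### Bodies

Take a cover of a cusp with fundamental group $\mathbb Z$. A *tail* is the set of points of depth $\ge1$ lying over a closed half-cylinder of its cross-section. The vertical annulus in its boundary is its *flap*.

A *body* is a 3-manifold $W$ with corners, possibly disconnected, with a locally isometric map to $N$. For large $d$, its part of depth $\le d$ must be compact, and its part of depth $\ge d$ must be a union of vertical rays starting at depth $d$. Its boundary must consist of:

* *doors*, which are components mapped homeomorphically onto surfaces $F^\uparrow$;
* a compact part along which $W$ is locally convex;
* finitely many flaps, along which tails can be attached, and next to which the convex part is horospherical of depth 1.

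Two bodies on opposite sides of a common door glue to a body. A body without doors, with its tails attached, is complete and locally convex.

A sequence of bodies in $N_n$ is *small* if its shadows are small, its convex boundary has bounded depth, and the base curves of its flaps have bounded length.

**Lemma 5.4.** Let $X\subset N_\infty^0$ be a compact connected submanifold such that every component of $X\cap\partial N_\infty^0$ contains an essential loop. Let $Q$ be a good group containing the image of $\pi_1X$. Then there is a body $W\subset\mathbb H^3/Q$ containing the lift of $X^\uparrow$ in its interior. It has one door for each degenerate end of $Q$, lying over a front and cutting off that end. The maps $\phi_n$ make $W$ into a small body in $N_n$.

*Proof.* Let $C_0$ be the closed convex hull of the $Q$-invariant lift of $X$. It contains the lift of $X^\uparrow$, since the relevant vertical rays end in $\Lambda_Q$. Let $C_1$ be the closed convex hull of $C_0$ and the parts of depth $\ge2$ of the $Q$-horoballs. Each of these deeper horoballs meets $C_0$, so $C_1$ is within bounded distance of their union with $C_0$.

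We claim that far from $C_0$, the set $C_1$ coincides with the union of these horoballs. Normalize one of them to be $B=\{t\ge1\}$ in the upper half-space model, and let $y\in\partial B$ be far from $C_0$. The set $C_0$ contains the vertical rays above its points and the vertical lines over $\Lambda_Q-\{\infty\}$. The other horoballs are based in $\Lambda_Q$ and have Euclidean diameter $\le1$. So the unit half-ball tangent to $B$ at $y$ misses both them and $C_0$. Its boundary plane therefore supports $C_1$, which proves the claim.

Let $C$ be the closed 1-neighborhood of $C_1$. In $C/Q$, cut off each degenerate end along $F^\uparrow$ for a distant front $F$. By (F1), or by inspection if $Q$ is elementary, what remains is a body $W$ together with finitely many tails.

The shadow of $W$ is compact, so we can pull back the metric of $N_n$ to $W$. The convex part of $\partial W$ is compact, and $C$ is an intersection of 1-neighborhoods of half-spaces, which are uniformly strictly convex. So local convexity persists. Doors and flaps persist because $\phi_n$ preserves depth and vertical rays. ∎

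A *cap* for a wall $F$ is a small body in $N_n$ whose only door is $\phi_n(F)^\uparrow$, and which lies on the positive side of that door.

**Lemma 5.5.** Every wall, in every limit, has a cap.

*Proof.* We use induction on $\xi(F)$.

Suppose first that $F$ is $\pi_1$-injective. Apply Lemma 5.4 with $X=F$ and $Q=\pi_1F$, and keep the part of $W$ on the positive side of $F$. Its other doors lie over fronts homeomorphic to essential subsurfaces of $F$. These have smaller $\xi$, and so can be capped, unless the whole positive side of $F$ in $\mathbb H^3/Q$ is a single degenerate end. In that case call $F$ *total*. There is then just one other door, over a front homeomorphic to $F$.

It thus suffices to cap a front $F$. We may use caps for walls of smaller $\xi$, and for non-total $\pi_1$-injective walls of the same $\xi$.

Take $w$ from Lemma 5.3. Call an embedded product $P\cong F\times[0,1]$ in $N_n^0$ *admissible* if:

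* it meets $\partial N_n^0$ in $\partial F\times[0,1]$;
* its bottom is $\phi_n(F)$ and its top is $2w$-regular;
* the set of tetrahedra meeting it belongs to $\mathcal T_n$.

This set of tetrahedra has bounded $\lambda$, so any sequence of admissible products is small.

The $\phi_n$-image of the region between $F$ and a fixed $w$-regular front beyond $F$ is admissible. Letting that front recede slowly gives admissible $P_n'$ in which the intrinsic distance from bottom to top tends to infinity. Among admissible products containing $P'_n$, choose $P_n$ with volume within 1 of the supremum.

Take a new limit $N_\infty$ based at the top of $P_n$. After a small isotopy, the top is $\phi_n(F_1)$ for a surface $F_1$. Within $P_n$ the bottom recedes to infinity. Hence $F_1$ separates $N_\infty^0$ into a noncompact part $P_\infty$, coming from $P_n$, and a positive side $Z$. The surface $F_1$ is $\pi_1$-injective in $P_\infty$. It suffices to cap $F_1$, since we can then attach $P_n^\uparrow$.

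*Case 1: $F_1$ compresses in $Z$.* Attach 2-handles in $Z$ to a collar of $F_1$ for as long as possible. This gives a compression body $V$, whose other frontier $\Sigma$ is $\pi_1$-injective in the rest of $Z$.

The surface $\Sigma$ is $\pi_1$-injective in the abstract union $P_n\cup V\cong V$, and hence in $P_\infty\cup V$. So it is $\pi_1$-injective in $N_\infty$. Its components with $\chi\ge0$ cut off compact regions away from $P_\infty$, and we add these to $V$. The other components are walls of smaller $\xi$. Their caps, together with $\phi_n(V)^\uparrow$, cap $F_1$.

*Case 2: $F_1$ is $\pi_1$-injective in $N_\infty$.* We may assume $F_1$ is total. In the cover corresponding to $\pi_1F_1$, the preimage of $F_1$ misses a neighborhood of the positive end, by (F2). So any other component of this preimage on the positive side is compact, and is a level surface by [Wa]. If there is one, then $Z$ is compact, and $\phi_n(Z)^\uparrow$ is a cap.

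Otherwise the positive side maps homeomorphically to $Z$, so $Z$ is a degenerate end $F_1\times[0,\infty)$. We show that this is impossible.

Suppose the bottom of $P_n$ stays at bounded distance from the top in $N_n$. Then $Z$ contains a second noncompact piece of the limit of $P_n$, with compact frontier. Since $Z$ has one end, $N_n^0-P_n$ has bounded diameter. This contradicts (S1) and (S2).

Suppose instead that the bottom does not stay at bounded distance. Then we can extend $P_n$ to the image of a distant $w$-regular front in $Z$. The result is admissible by (S1) and (S3), and its volume is larger by more than 1. This contradicts the choice of $P_n$. ∎

### Proof of Proposition 5.1

If $K_n$ misses $N_n^0$, use a horoball. Otherwise cover $K_n\cap N_n^0$ by $A_n\in\mathcal T_n$ with bounded $\lambda$, and regard $A_n$ as a subset of $N_n^0$.

**Gaps.** Foliate each boundary torus meeting $A_n$ by shortest closed Euclidean geodesics. These leaves have bounded length. The leaves missing $A_n$ form boundedly many disjoint open annuli, which we call *gaps*. A gap is *long* if it is not small. By (S1), we can enlarge $A_n$ to a small union of tetrahedra $A_n^+$, with bounded $\lambda$, which contains these tori apart from their long gaps.

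**A body containing $(A_n^+)^\uparrow$.** Take a limit based at the frontier faces of $A_n^+$. Add to $A_n^+$ the image of a fixed large compact submanifold of $N_\infty^0$. Its frontier is then $\phi_n(\Sigma)$ for a fixed surface $\Sigma$.

Compress $\Sigma$ in $N_\infty^0$ for as long as possible, and discard the components with $\chi\ge0$. Each operation changes the region bounded by the surface only by a compact set. We obtain a small region $A_n'$ with frontier $\phi_n(\Sigma')$, where $\Sigma'$ is a union of $\pi_1$-injective walls. It agrees with $A_n^+$ outside $\phi_n(X)$ for some compact $X\supset\Sigma\cup\Sigma'$.

Enlarge $X$ so that Lemma 5.4 applies in each component of $N_\infty$, using Lemma 5.2(a). Let $W$ be the resulting body, and cut it along $\Sigma'^\uparrow$. Each component of $\Sigma'$ gives two doors. At one of them $W$ lies on the side opposite to $A_n'$, and we glue $(A_n')^\uparrow$ there. Cap all remaining doors by Lemma 5.5.

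The result $W_n$ is a small body without doors, and $(A_n^+)^\uparrow$ lifts to it. Indeed, points over $A_n'$ lift to $(A_n')^\uparrow$, and the other points lie in $\phi_n(X)^\uparrow$ and lift to $W$.

**Bridging the long gaps.** Attach tails to $W_n$. For large $d$, the cross-section at depth $d$ then covers a union of cusp tori.

Let $U$ be a long gap, pushed to depth $d$. Lift it starting from the already chosen lift of one of its boundary leaves. Since $W_n$ has small shadow and $U$ is not small, this lift lies in a tail apart from a small initial annulus. The same holds starting from the other boundary leaf.

The two small annuli do not exhaust $U$. Choose a leaf of $U$ far from both. Cut the two tails along the vertical annulus over that leaf, discard the infinite parts, and glue the cut ends. No tail is used twice, because the gaps are disjoint.

We obtain a complete locally convex manifold with small projection and with boundary of bounded depth. The union of $(A_n^+)^\uparrow$ and the long gaps at depth $d$ lifts to it. Every loop in $K_n$ based in $A_n$ is homotopic into this union. Now apply (F4) to the component containing the base point. ∎

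## 6. Minor subgroups

The first lemma is a version of the Nielsen method in negative curvature. Compare [KW, BS].

**Lemma 6.1.** Given $\kappa,\eta>0$ and $s$, there is $R$ with the following property. Let $G$ be a group of isometries of a complete simply connected manifold of curvature $\le-\kappa$. Suppose $G$ is generated by nontrivial subgroups $H_1,\dots,H_m$ and elements $t_1,\dots,t_r$, with $m+r\le s$. Suppose $H_j$ preserves a nonempty closed convex set $C_j$, and its nontrivial elements move every point of $\partial C_j$ by at least $\eta$.

Then we can conjugate the pairs $(H_j,C_j)$ in $G$ and change the $t_i$, keeping a generating system, so that one of the following holds:

* (a) $d(C_i,C_j)\le R$ for some $i\ne j$;
* (b) $d(C_j,t_1C_j)\le R$ for some $j$;
* (c) $t_1$ moves some point by at most $R$;
* (d) $G=H_1*\dots*H_m*F_r$, and every nontrivial element not conjugate into some $H_j$ is loxodromic.

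*Proof.* The case $m+r\le1$ is clear. Consider minimal trees for the abstract free product, with trivial edge stabilizers and two kinds of vertices. *Special* vertices are stabilized by the conjugates of the $H_j$. All other vertices have trivial stabilizer and valence $\ge3$. There are at most $3s$ orbits of edges.

Realize such a tree equivariantly. Special vertices go to their convex sets, other vertices go to points, and edges go to segments joining the corresponding sets. Choose a tree and realization whose total length, over edge orbits, is within 1 of the infimum.

For any prescribed function $\Psi$, the pigeonhole principle gives $\rho\ge1$, bounded in terms of $s$ and $\Psi$, such that each edge has length $\le\rho$ (*short*) or $\ge\Psi(\rho)$.

Suppose the short edges of the quotient graph join two special vertices or contain a circuit. Take a minimal such path or circuit, and a maximal tree containing the path, or all but one edge of the circuit. The associated generators satisfy (a), (b) or (c) with $R=3s\rho$.

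Otherwise, collapse the short edges and realize the others by shortest segments. The total length is now within $e=1+18s^2\rho$ of the infimum, and each edge has length $\ge\Psi(\rho)-e$. Consider two edges at a vertex, with initial points $x$ and $x'$.

* If $d(x,x')\ge\eta$, they diverge in bounded time, because they make angles $\ge\pi/2$ with $[x,x']$.
* If $d(x,x')<\eta$, they are not related by the vertex stabilizer. They again diverge in bounded time, since otherwise folding their initial segments would save more than $e$ in length.

So the path consisting of the two edges and $[x,x']$ is geodesic up to an additive error depending only on $\kappa,\eta,e$. Choose $\Psi(\rho)$ large compared with this error and $e$. By the local-to-global principle, reduced edge paths map to uniform quasigeodesics. This gives (d). ∎

Now let $N=\mathbb H^3/\Gamma$ have finite volume and systole $\ge\varepsilon$. For a nontrivial finitely generated $H\le\Gamma$ put $\beta(H)=1-\chi(H)\ge1$. This is additive over free products.

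**Lemma 6.2.** We have $\beta(\langle H_1,H_2\rangle)\le\beta(H_1)+\beta(H_2)$. If $P$ is a cusp group with $H\cap P\ne1$, then $\beta(\langle H,P\rangle)\le\beta(H)$.

*Proof.* By [LL], $\beta(H)=1+b_1^{(2)}(H)$. By [PT], this is the von Neumann dimension of the space of cocycles $Z^1(H;\mathcal U\Gamma)$, where $\mathcal U\Gamma$ is the algebra of affiliated operators. A cocycle on a join is determined by its two restrictions, which gives the first inequality.

For $p,q\in P$, a cocycle satisfies $(1-p)c(q)=(1-q)c(p)$, and $1-p$ is invertible when $p\neq1$. So a cocycle on $\langle H,P\rangle$ is determined by its restriction to $H$. ∎

Call a nontrivial finitely generated $J\le\Gamma$ *indecomposable* if it is elliptic in every free splitting of $J$ in which its parabolics are elliptic. Every finitely generated $H\le\Gamma$ has a Grushko decomposition relative to parabolics,
$$H=J_1*\dots*J_m*F_r.$$
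The *factors* $J_i$ are indecomposable and unique up to conjugacy, and every parabolic subgroup of $H$ is conjugate into one of them. A factor is either parabolic or nonelementary.

For a nonelementary indecomposable $J$, let $B(J)\subset\mathcal V$ be the set of tetrahedra meeting the image of $CC(J)$. By the loop theorem, $\partial CC(J)$ is $\pi_1$-injective. So its part over $N^0$ has intrinsic injectivity radius $\ge\min(\varepsilon,\mu)/2$. By (F2) and (F3) we obtain:

**(∗)** The part of $\partial CC(J)$ over $N^0$ is covered by a number of unit balls bounded in terms of $\beta(J)$ and $\varepsilon$. In particular, $\lambda(B(J))$ is bounded in the same terms.

Given a tangle $\mathcal T$, call $H$ *minor* if $B(J)\in\mathcal T$ for every nonelementary factor $J$ of $H$. Cyclic groups and cusp groups are minor. Virtual fibers and finite-index subgroups are indecomposable with $B=\mathcal V$, so they are not minor. Thus a minor group is geometrically finite, and its limit set is not $S^2$.

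**Proposition 6.3.** There is $\theta=\theta(k,\varepsilon)$ such that, if $\mathcal T$ has order $\ge\theta$ and $H_1,H_2$ are minor with $\beta(H_i)\le k$, then $\langle H_1,H_2\rangle$ is minor.

*Proof.* Otherwise take counterexamples $N_n$ with orders tending to infinity, and let $G_n$ be the joins. By (∗) and Proposition 5.1, the factors of the two given groups are confined. So $G_n$ is generated by $m$ confined subgroups and $r$ elements, with $m+r\le2k$.

The confining convex sets have boundary of bounded depth. Together with the systole bound, this provides an $\eta$ for Lemma 6.1 that is independent of $n$.

In cases (a)–(c), take the convex sets involved, if any, together with the segment of length $\le R$. Their projection to $N_n$ is small and path connected. By Proposition 5.1, the group $\langle H_i,H_j\rangle$, $\langle H_j,t_1\rangle$ or $\langle t_1\rangle$, in the notation of that lemma, is confined. This gives a new generating system with smaller $m+2r$.

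After boundedly many steps we reach (d). Each nonelementary factor $J_n$ of $G_n$ is then conjugate into a confined group, so its convex core has small image. Since $\beta(J_n)\le2k$, (∗) and (S3) give $B(J_n)\in\mathcal T_n$. So $G_n$ is minor, a contradiction. ∎

Fix a tangle of this order. Call $H$ *full* if it contains every cusp group that it meets nontrivially. A *move* replaces $H$ by $\langle H,P\rangle$, where $P$ is a cusp group with $H\cap P\ne1$. By Lemma 6.2 and Proposition 6.3, any number of moves applied to a minor group with $\beta\le k$ gives a minor group with no larger $\beta$.

**Proposition 6.4.** Every minor $H$ with $\beta(H)\le k$ can be made full by finitely many moves.

*Proof.* Suppose first that $H$ is indecomposable. If it is parabolic, one move suffices. Otherwise, moves preserve indecomposability. So it is enough to show that every ascending chain $J_1\le J_2\le\cdots$ of nonelementary indecomposable minor groups with $\beta\le k$ stabilizes.

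Since $B(J_i)\ne\mathcal V$, every point of $CC(J_i)$ over $N^0$ is joined to $\partial CC(J_i)$ by a path over $N^0$ of length $\le\operatorname{diam}N^0$. By (∗), the number of $J_i$-orbits of lifted tetrahedra meeting $\operatorname{hull}(\Lambda_{J_i})$ is bounded independently of $i$.

Consider the tetrahedra and horoballs that meet $\bigcup_i\operatorname{hull}(\Lambda_{J_i})$. Their intersection graph is connected. The group $\bigcup_i J_i$ acts on it with finite quotient and with stabilizers contained in copies of $\mathbb Z^2$. So this group is finitely generated, and the chain stabilizes.

In general, write $H=J_1*\dots*J_m*F_r$, and make each $J_j$ into a full indecomposable $J_j^*$. The same moves turn $H$ into $H'=\langle J_1^*,\dots,J_m^*,F_r\rangle$. Let $H'$ have $m'$ factors and free rank $r'$.

As in Stallings's proof of Grushko's theorem, fold the graph of groups given by these generators onto the decomposition of $H'$. Edge groups stay trivial. A fold either preserves the nontrivial vertex groups up to conjugacy, or merges two of them, or removes a loop and creates at most one new nontrivial vertex group.

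So $m'+2r'\le m+2r$, with equality only if the factors of $H'$ are conjugates of the $J_j^*$. In that case $H'$ is full. Otherwise we repeat the construction. ∎

## 7. Proof of Theorem 4.1

Suppose $N$ has a tangle of the order $\theta(k,\varepsilon)$ given by Proposition 6.3. All constants introduced in this section are independent of $\varepsilon$.

Let $H$ be nontrivial, full and minor. Let $\operatorname{Thin}(H)$ be the set of points of $\mathbb H^3$ moved at most $\mu$ by a nontrivial element of $H$. It consists of the $H$-horoballs and of tubes disjoint from all the horoballs. Let $C(H)$ be the closed 1-neighborhood of the convex hull of
$$\operatorname{hull}(\Lambda_H)\cup\operatorname{Thin}(H).$$
This union is uniformly quasiconvex, so $C(H)$ lies within a universal distance $c_0$ of it. In particular $C(H)\ne\mathbb H^3$. Call $H$ *$D$-shallow* if every point of $C(H)$ of depth $>D$ lies in an $H$-horoball.

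**Lemma 7.1.** There is $c=c(k)>c_0$ with the following property. Let $H_1,H_2$ be nontrivial, full, minor and $D$-shallow, with $d(C(H_1),C(H_2))\le R$. Let $H'$ be either $\langle H_1,H_2\rangle$, or $\langle H_1,t\rangle$ where $H_2=tH_1t^{-1}$. If $H$ is a full minor group with $\beta(H)\le k$ obtained from $H'$ by moves, then $H$ is $(D+R+c)$-shallow.

*Proof.* It suffices to bound the depth of $\operatorname{hull}(\Lambda_H)$ in a horoball $B$ that is not an $H$-horoball. If $H$ is elementary, then $\Lambda_H=\Lambda_{H_1}$ and this is clear.

Otherwise, the base point of $B$ is not in $\Lambda_H$, because $H$ is geometrically finite. Moving vertically, it suffices to consider a point $x\in\partial\operatorname{hull}(\Lambda_H)$, of depth $d$ in $B$.

By (F3), the image of $x$ lies on an essential simple loop in $\partial CC(H)$ of length $\le c_1(k)$. If $d>c_1$, this loop lifts to a closed curve in $B$. The curve separates the limit set into nonempty closed sets $\Lambda^+$ and $\Lambda^-$. Every geodesic from $\Lambda^+$ to $\Lambda^-$ lies in the hull, so it meets the cone on the curve from $x$. Hence, seen from $x$, the sets $\Lambda^\pm$ are at least some angle $\alpha(k)>0$ apart.

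Call a nonempty $Y\subset\Lambda_H$ *one-sided* if each $H$-translate of $Y$ lies in $\Lambda^+$ or in $\Lambda^-$. Suppose $Y$ is one-sided, and a subgroup $E\le H$ is generated by elements $s$ with $sY\cap Y\ne\emptyset$. Then the closure of $EY$ is one-sided, and hence so is $\Lambda_E$.

Join $C(H_1)$ to $C(H_2)$ by a segment of length $\le R+1$. Every $H$-translate of these three convex sets is at distance $\ge d-D-R-1$ from $x$. If this distance exceeds a constant depending only on $k$, every translate of their union subtends an angle less than $\alpha$ at $x$. Then $\Lambda_{H_1}\cup\Lambda_{H_2}$ is one-sided, and hence so is $\Lambda_{H'}$.

Each move adjoins a group that fixes a point of the current limit set. So $\Lambda_H$ is one-sided, which is absurd. ∎

**The filled metric.** Let $\kappa>0$ be a universal constant such that the $2\pi$-theorem fills slopes of length 7 with curvature $\le-\kappa$. Let $R$ be given by Lemma 6.1 for $\kappa$, $\eta=\mu$ and $s=k$. Put
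$$D_*=(2k+2)(R+c),\qquad L(k)=7e^{D_*}.$$
The filled manifold $M$ then has a metric of curvature $\le-\kappa$ that agrees with that of $N$ up to depth $D_*$. Let $\pi:\Gamma\to G=\pi_1M$ be the quotient map. The part of $\mathbb H^3$ of depth $\le D_*$ covers the corresponding part of $\widetilde M$, with deck group $\ker\pi$.

Let $H$ be full, minor and $D$-shallow, with $D<D_*$. The cusps of $C(H)/H$ map homeomorphically to cusps of $N$. Replace them by the filling solid tori. This gives a complete locally convex manifold immersed in $M$. By (F4), it is the quotient by $\pi(H)$ of a convex set $\overline C(H)\subsetneq\widetilde M$.

Nontrivial elements of $\pi(H)$ move points of $\partial\overline C(H)$ by at least $\mu$. Indeed, a shorter essential loop at a boundary point would miss the solid tori, and so would put that point in $\operatorname{Thin}(H)$.

**The induction.** A *system* consists of full minor groups $H_1,\dots,H_m$ and elements $t_1,\dots,t_r\in G$, such that the $\pi(H_j)$ and the $t_i$ generate $G$, and
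$$\sum_j\beta(H_j)+r\le k.$$
We discard any term that is trivial in $G$.

Start with $m=0$ and at most $k$ generators. We will repeatedly lower $m+2r$, so that after $i$ steps all the groups are $D_i$-shallow, where $D_i=i(R+c)$. There are at most $2k$ steps. At each step, apply Lemma 6.1 in $\widetilde M$.

In cases (a) and (b), a segment of length $\le R$ joins the two convex sets. If it has a point of depth $>D_i+R$, then both sets contain the same lifted solid torus, and we replace the segment by a point on the boundary of that solid torus. So the segment lifts to $\mathbb H^3$.

After conjugating by an element of $\ker\pi$, or choosing a suitable lift of $t_1$, we are in the situation of Lemma 7.1. The join is minor by Proposition 6.3. Make it full by Proposition 6.4. The result is $D_{i+1}$-shallow, and Lemma 6.2 preserves the bound on $\sum\beta+r$.

In case (c), if the point has depth $>R$, then $t_1\in\pi(P)$ for some cusp group $P$. Replace $t_1$ by $P$. Otherwise the segment lifts, so $t_1$ has a lift $t\in\Gamma$ that moves a point by at most $R$. If $t$ is parabolic, replace $t_1$ by the cusp group of $t$. If $t$ is loxodromic, its axis has depth $\le R$, and we replace $t_1$ by $\langle t\rangle$.

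Eventually (d) holds. Since $G$ is one-ended, $G=\pi(H_1)$. So the cocompact group $G$ preserves the nonempty proper closed convex set $\overline C(H_1)$. This is impossible. ∎

## 8. From tangles to genus

The next argument is in the spirit of [HSW].

**Proposition 8.1.** Suppose $N$ has no tangle of order $\theta>4$, and let $M$ be a closed hyperbolic filling of $N$. Put $h=9\theta+1$. Then $M$ contains a family of disjoint, pairwise nonparallel, two-sided incompressible surfaces of genus $\le h$, possibly empty, that cuts it into pieces of Heegaard genus $\le h$.

*Proof.* Take the 0-, 1- and 2-handles dual to the tetrahedra, interior faces and interior edges of $N^0$. Their union $N^*$ is $N^0$ with some balls removed. For $A\subset\mathcal V$, let $U_A$ be the union of the handles whose incident tetrahedra all lie in $A$.

For a closed surface $S$, let $\|S\|$ be the sum of $\max(0,-\chi)$ over its components. One surgery increases this by at most 2. We have $\|\partial N^*\|=0$, and $U_A\sqcup U_{\mathcal V-A}$ is obtained from $N^*$ by deleting at most $4\lambda(A)$ handles. So $\|\partial U_A\|\le8\lambda(A)$.

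Root the trivalent tree of §4 at the midpoint of an edge, and assemble $N^*$ from the leaves towards the root. At a node $A=A_1\sqcup A_2$, we attach fewer than $\theta$ 1-handles to $U_{A_1}\sqcup U_{A_2}$, followed by 2-handles. The boundary involved always has norm $\le18\theta$. Finally, fill in the balls and solid tori. This builds $M$ from handles so that every component of every level surface has genus $\le h$.

We now use thin position [ST, SSS]. Any generalized Heegaard splitting can be thinned, without increasing the largest genus of a connected thick surface, until every thin surface is incompressible or a sphere. The thin surfaces then have genus $\le h$, and the pieces between them have Heegaard genus $\le h$.

Absorb the outermost balls bounded by thin spheres into the adjacent pieces. Then keep one thin surface from each parallelism class. This gives the required family. ∎

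The number of surfaces is bounded by a weighted Euler characteristic. The idea goes back to Linnell's accessibility theorem. Exponential weights of this kind appear in the work of Weidmann and of Hill on accessibility.

**Proposition 8.2.** A closed hyperbolic $M$ of rank $k$ contains at most $3^{3h+1}k$ disjoint, pairwise nonparallel, two-sided incompressible surfaces of genus $\le h$.

*Proof.* Let $\mathcal F$ be such a family, with $|\mathcal F|\ge2$. No member is a fiber or semifiber, so all are quasi-Fuchsian. Let $G=\pi_1M$ act on the dual tree. No complementary piece is a product, so each edge group is a proper subgroup of the adjacent vertex groups. Call a subgroup *closed* if it is $G$ or an intersection of edge stabilizers.

*Chains of closed subgroups have length at most $3h$.* Let $I\le G_e=\pi_1F$ be closed, and let $\Lambda_e$ be the limit circle of $G_e$. For an edge $e'\ne e$, let $D_{e'}$ be the open disk in $S^2$ bounded by $\Lambda_{e'}$ on the side away from $e$. If $g\in G_e$ and $ge'\ne e'$, then $D_{e'}$ and $gD_{e'}$ are disjoint and lie on the same side of $\Lambda_e$.

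Suppose $I$ is nonelementary and $g\in G_e-I$. Choose $e'$ fixed by $I$ but not by $g$. Pairs of points of $\Lambda_I$ are joined by arcs in $D_{e'}$, and pairs of points of $g\Lambda_I$ by arcs in $gD_{e'}$. So $\Lambda_I$ and $g\Lambda_I$ are unlinked in $\Lambda_e$, and their convex hulls in $\widetilde F=\mathbb H^2$ have disjoint interiors. Thus $I$ is the group of a connected essential subsurface of $F$. Along a strictly increasing chain of such groups, $\xi$ increases strictly within $[0,3h-3]$.

Suppose $I=\langle g^n\rangle$ with $1\neq g\in G_e$, and let $e'\ne e$ be fixed by $I$. The finitely many disks $g^jD_{e'}$ each contain an arc joining the fixed points of $g$. So they are linearly ordered, and $g$ preserves the order. Hence $g$ fixes $e'$. Thus $I$ is maximal cyclic in $G_e$. The bound on chains follows.

*Weights.* For $E\le G$, let $\overline E$ be the least closed subgroup containing $E$. Put $w(E)=3^{-j}$, where $j\le3h$ is the greatest length of a chain of closed subgroups ending at $\overline E$. For subgroups $E\le V$ and any subgroup $K$, we have
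$$w(E)-w(V)\ \ge\ w(\langle E,K\rangle)-w(\langle V,K\rangle).\tag{1}$$
Indeed, equality holds if $\overline E=\overline V$ or $K\le\overline E$. Otherwise the left side is at least $\frac23w(E)$ and the right side is at most $\frac13w(E)$.

For a finite graph of groups mapping to $G$, put
$$\Phi=\sum_e w(G_e)-\sum_v w(G_v),$$
where $w$ is evaluated on images in $G$. For a rose with $k$ petals and trivial groups, $\Phi\le k-1$.

The splitting dual to $\mathcal F$ is minimal and has finitely generated edge groups. So it is obtained from this rose by finitely many subdivisions, vertex morphisms and folds [Du]. Subdivisions and vertex morphisms preserve $\Phi$. None of the three types of fold increases it:

1. Two edges $E_1,E_2$ and their distinct endpoints $V_1,V_2$ become $\langle E_1,E_2\rangle$ and $\langle V_1,V_2\rangle$. Apply (1) to $(E_1,V_1)$ with $K=E_2$, and to $(E_2,V_2)$ with $K=V_1$, and add.
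2. An edge $E$ and its endpoint $V$ become $\langle E,g\rangle$ and $\langle V,g\rangle$. Apply (1).
3. Two edges $E_1,E_2$ with the same endpoint $V$ become $\langle E_1,E_2\rangle$, and $V$ is enlarged. Use $w(V)\le w(E_1)$ and $w(\langle E_1,E_2\rangle)\le w(E_2)$.

In the final splitting, edge groups are closed and are proper in the adjacent vertex groups. So $w(G_v)\le w(G_e)/3$ whenever $e$ is incident to $v$. Therefore
$$k-1\ \ge\ \sum_v\Big(\tfrac12\sum_{e\text{ at }v}w(G_e)-w(G_v)\Big)\ \ge\ \tfrac13\sum_ew(G_e)\ \ge\ 3^{-3h-1}|\mathcal F|.\qquad∎$$

## 9. Proof of Theorem 1.1

Let $M$ have rank $\le k$. It then has at most $k$ boundary tori.

**Closed hyperbolic manifolds.** Take $L(k)$ from Theorem 4.1, then $\varepsilon$ and $N$ from Proposition 3.1, and then $\theta(k,\varepsilon)$. These constants depend only on $k$. By Theorem 4.1, $N$ has no tangle of order $\theta$. Propositions 8.1 and 8.2, together with (F5), give a bound $g(M)\le f_0(k)$.

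**Cusped hyperbolic manifolds.** For any $h$, the manifold $M$ has a closed hyperbolic filling in which every Heegaard surface of genus $\le h$ is isotopic to a Heegaard surface of $M$. This is due to Moriah–Rubinstein and Rieck–Sedgwick; see [FP]. Filling does not increase the rank. Taking $h=f_0(k)$ gives $g(M)\le f_0(k)$.

**Other geometric manifolds.** For a Seifert manifold, the rank bounds the rank of the base orbifold group. This bounds the genus of the base and the number of exceptional fibers, and hence the Heegaard genus (compare [BZ]). Torus bundles and semibundles have uniformly bounded genus.

**The general case.** Rank is additive and genus is subadditive under connected sum. So we may assume that $M$ is irreducible and is not covered above.

Glue a figure-eight knot exterior to each boundary torus. The result is closed and irreducible, has rank $\le3k$, and has the JSJ pieces of $M$ among its own. Its JSJ splitting is 4-acylindrical [WZ].

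By Weidmann's theorems [We1, We2], in a minimal 4-acylindrical splitting with edge groups $\mathbb Z^2$, the number of edges and the ranks of the vertex groups are bounded in terms of the rank of the whole group. So $M$ is cut by boundedly many tori into hyperbolic and Seifert pieces of bounded rank. These pieces have bounded genus by the previous cases, and (F5) completes the proof. ∎

## References

[Ag] I. Agol, *Tameness of hyperbolic 3-manifolds*, arXiv:math/0405568.

[AST] I. Agol, P. Storm, W. Thurston, *Lower bounds on volumes of hyperbolic Haken 3-manifolds*, J. Amer. Math. Soc. 20 (2007).

[BB] J. Brock, K. Bromberg, *On the density of geometrically finite Kleinian groups*, Acta Math. 192 (2004).

[BCW] D. Bachman, D. Cooper, M. White, *Large embedded balls and Heegaard genus in negative curvature*, Algebr. Geom. Topol. 4 (2004).

[Bo] F. Bonahon, *Bouts des variétés hyperboliques de dimension 3*, Ann. of Math. 124 (1986).

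[BS] I. Biringer, J. Souto, *Thick hyperbolic 3-manifolds with bounded rank*, arXiv:1708.01774.

[BZ] M. Boileau, H. Zieschang, *Heegaard genus of closed orientable Seifert 3-manifolds*, Invent. Math. 76 (1984).

[Ca1] R. Canary, *Ends of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 6 (1993).

[Ca2] R. Canary, *A covering theorem for hyperbolic 3-manifolds and its applications*, Topology 35 (1996).

[CG] D. Calegari, D. Gabai, *Shrinkwrapping and the taming of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 19 (2006).

[CR] M. Moore Campisi, M. Rathbun, *High distance knots in closed 3-manifolds*, arXiv:0911.3675.

[Du] M. Dunwoody, *Folding sequences*, Geom. Topol. Monogr. 1 (1998).

[FHS] M. Freedman, J. Hass, P. Scott, *Least area incompressible surfaces in 3-manifolds*, Invent. Math. 71 (1983).

[FP] D. Futer, J. Purcell, *Explicit Dehn filling and Heegaard splittings*, Comm. Anal. Geom. 21 (2013).

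[FPS] D. Futer, J. Purcell, S. Schleimer, *Effective bilipschitz bounds on drilling and filling*, arXiv:1907.13502.

[HK] C. Hodgson, S. Kerckhoff, *Universal bounds for hyperbolic Dehn surgery*, Ann. of Math. 162 (2005); *The shape of hyperbolic Dehn surgery space*, Geom. Topol. 12 (2008).

[HSW] K. Huszár, J. Spreer, U. Wagner, *On the treewidth of triangulated 3-manifolds*, arXiv:1712.00434.

[KW] I. Kapovich, R. Weidmann, *Freely indecomposable groups acting on hyperbolic spaces*, Internat. J. Algebra Comput. 14 (2004).

[Li] T. Li, *Rank and genus of 3-manifolds*, J. Amer. Math. Soc. 26 (2013).

[LL] J. Lott, W. Lück, *$L^2$-topological invariants of 3-manifolds*, Invent. Math. 120 (1995).

[PT] J. Peterson, A. Thom, *Group cocycles and the ring of affiliated operators*, Invent. Math. 185 (2011).

[RS] N. Robertson, P. Seymour, *Graph minors X: Obstructions to tree-decomposition*, J. Combin. Theory Ser. B 52 (1991).

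[SSS] M. Scharlemann, J. Schultens, T. Saito, *Lecture Notes on Generalized Heegaard Splittings*, World Scientific, 2016.

[ST] M. Scharlemann, A. Thompson, *Thin position for 3-manifolds*, Contemp. Math. 164 (1994).

[STo] M. Scharlemann, M. Tomova, *Alternate Heegaard genus bounds distance*, Geom. Topol. 10 (2006).

[SW] J. Schultens, R. Weidmann, *On the geometric and the algebraic rank of graph manifolds*, Pacific J. Math. 231 (2007).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[We1] R. Weidmann, *The Nielsen method for groups acting on trees*, Proc. London Math. Soc. 85 (2002).

[We2] R. Weidmann, *A rank formula for acylindrical splittings*, Ann. Fac. Sci. Toulouse Math. 24 (2015).

[WZ] H. Wilton, P. Zalesskii, *Profinite properties of graph manifolds*, Geom. Dedicata 147 (2010).

[Ze] M. Zevenbergen, *Arithmetic hyperbolic manifolds with bounded rank*, arXiv:2610.18841.
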